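\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\R{\mathbb R}
\def\K{\mathbb K}\def\F{\mathbb F}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\hg{\widehat{\g}}\def\tg{\widetilde{\g}}
\def\GG{\mathfrak G}\def\hG{\widehat{\GG}}\def\LL{\mathfrak L}
\def\ZZ{\mathfrak Z}\def\MM{\mathfrak M}
\def\kk{\mathfrak k}\def\jj{\mathfrak j}\def\fl{\mathfrak l}\def\fu{\mathfrak u}
\def\fz{\mathfrak z}\def\fm{\mathfrak m}\def\fs{\mathfrak s}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}
\def\CC{\mathcal C}\def\M{\mathcal M}\def\NN{\mathcal N}\def\PP{\mathcal P}
\def\T{\mathcal T}\def\U{\mathcal U}\def\E{\mathcal E}
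\def\one{\mathbf 1}\def\ot{\otimes}\def\p{\partial}\def\td{t\frac{d}{dt}}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Der}{Der}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\title[Irreducible smooth modules]{\bf Irreducible smooth representations of affine Kac-Moody algebras and formal connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give complete invariants for all irreducible smooth modules over an untwisted affine Kac-Moody algebra, with no weight or local finiteness assumption. The first invariant is a type, a coset of formal connections defined over a finitely generated extension of $\C$. At a noncritical level the second is an irreducible module over a Noetherian ring of twisted differential operators, whose coefficients lie in the tensor product of a Weyl algebra and the enveloping algebra of a reductive Lie algebra. Every irreducible smooth module is the socle of exactly one standard module built from such data. The reduction to types holds at every level and is a bijection on indecomposable injective smooth modules.
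\vskip.3cm
\noindent{\bf Keywords:} Affine Kac-Moody algebras, smooth modules, irreducible modules, formal connections, Moy-Prasad filtrations

\noindent{\bf Mathematics Subject Classification} 2020: 17B10, 17B67, 17B69.
\end{abstract}

\maketitle

\section{Introduction}

Affine Kac-Moody algebras are the current algebras of conformal field theory, and the modules on which the currents are well defined fields are the smooth ones. These are the same as the modules over universal affine vertex algebras. They are also basic objects of the local geometric Langlands program.

The best understood smooth modules are those of positive energy. The irreducible graded ones correspond to irreducible modules over the underlying simple Lie algebra \cite{FZ}, see also \cite{FKr}. Highest weight modules were characterized by local nilpotency in \cite{MZ1}, and Whittaker modules over $A_1^{(1)}$ were described in \cite{ALZ}.

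Futorny, Guo, Xue and Zhao \cite{FGXZ} stressed how little is known beyond these classes. They constructed smooth modules related to Takiff algebras and decided their irreducibility for $A_1^{(1)}$. Similar modules arise from connections with unramified irregular singularities \cite{Fe,FR,CFRW,S}. For a regular semisimple leading term, Fedorov \cite{Fe} and Sun \cite{S} relate them to differential operators through the Wakimoto realization.

All these works treat particular families. For the Virasoro algebra, Mazorchuk and Zhao \cite{MZ2} described every irreducible smooth module in terms of finite-dimensional Lie algebras. To our knowledge, no parametrization covering all irreducible smooth modules has been available for any affine algebra, even for $A_1^{(1)}$. We give one for all untwisted affine algebras.

Let $\g$ be a simple finite-dimensional Lie algebra, let $\hg=\g\ot\C[t^{\pm1}]\oplus\C K$, and fix a level $\kappa\in\C$. We consider formal connections $\nabla=\kappa\td+A$, where $A\in\g\ot\Omega((t))$ and $\Omega$ is a large algebraically closed extension of $\C$. In Section 3 we partition the set of connections into cosets, called \emph{types}. A type $\tau$ has a field of definition $\C(\tau)$ of finite transcendence degree $n(\tau)$. It determines a pronilpotent subalgebra $\kk_\tau$ of the affine algebra over $\C(\tau)$, whose elements are loop elements shifted by scalars. Let $\T$ be a set of representatives of the $\Aut(\Omega/\C)$-orbits of types.

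Let $\CC_\tau$ be the category of smooth $\hg$-modules of level $\kappa$ which carry a commuting action of the differential operators of $\C(\tau)$, and on which $\kk_\tau$ is locally nilpotent. For $\M\in\CC_\tau$ we form the smooth $\hg$-module
$$I(\M)=\M\big/\textstyle\sum_i\p_i\M,$$
where the $\p_i$ are the partial derivatives for a transcendence basis of $\C(\tau)$.

A nonzero module is \emph{uniform} if any two nonzero submodules intersect nontrivially. Two uniform modules are \emph{equivalent} if they have isomorphic nonzero submodules. The equivalence classes correspond to the indecomposable injective objects. The main results are the next two theorems (cf. Theorem \ref{main} and Theorem \ref{top}).

\begin{thm}\label{A}
Let $\kappa\in\C$ be arbitrary.
\begin{enumerate}[(1)]
\item For every irreducible smooth $\hg$-module $M$ of level $\kappa$ there are a unique $\tau\in\T$ and an irreducible $\M\in\CC_\tau$, unique up to isomorphism, such that $M$ embeds in $I(\M)$. Then $M$ is the socle of $I(\M)$. Moreover, $\tau$ is the only member of $\T$ with $H^{n(\tau)}(\kk_\tau,\C(\tau)\ot M)\neq0$.
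\item The functors $I$ give a bijection from the disjoint union, over $\tau\in\T$, of the sets of classes of uniform objects of $\CC_\tau$ onto the set of classes of uniform smooth $\hg$-modules of level $\kappa$.
\end{enumerate}
\end{thm}

\begin{thm}\label{B}
Let $\kappa\neq-h^\vee$, $\tau\in\T$, $\K=\C(\tau)$ and $n=n(\tau)$. One can attach to $\tau$ a Noetherian ring
$$R_\tau=\bigoplus_{\alpha\in\Z_+^n}\xi_1^{\alpha_1}\cdots\xi_n^{\alpha_n}R^0,\qquad R^0\cong U(\fl)\ot_\K\mathcal A_m(\K),$$
and a finite-dimensional nilpotent Lie subalgebra $\fu_\tau\subset R^0$. Here $\fl$ is a finite-dimensional reductive Lie algebra over $\K$, $\mathcal A_m(\K)$ is a Weyl algebra, $\ad\xi_i$ restricts to a derivation of $R^0$ extending $\p_i$, and $[\xi_i,\xi_j]\in R^0$. There is a bijection $V\mapsto L(V)$ from the irreducible $R_\tau$-modules on which $\fu_\tau$ is locally nilpotent onto the irreducible objects of $\CC_\tau$.

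Hence every irreducible smooth $\hg$-module of level $\kappa$ is the socle of the \emph{standard module} $M(\tau,V)=I(L(V))$ for exactly one pair $(\tau,V)$. If $\C(\tau)=\C$, then every $M(\tau,V)$ is irreducible.
\end{thm}

Two questions are not settled here. First, when $\C(\tau)\neq\C$ we do not determine which irreducible $\M$ give a nonzero socle in $I(\M)$. Both cases occur (Examples \ref{ex2} and \ref{ex3}). So the parametrization of irreducible modules is an injection, whereas Theorem \ref{A}(2) is a bijection. The analogous question for Weyl algebras asks which irreducible modules over differential operators with rational coefficients contain an irreducible module over those with polynomial coefficients; see \cite{Bl} for one variable. Second, at the critical level we do not describe the irreducible objects of $\CC_\tau$.

Several ideas come from $p$-adic groups. We use the filtrations and the rationality argument of Moy and Prasad \cite{MP}. The algebras $\kk_\tau$ are modelled on Yu's groups \cite{Yu}, and Theorem \ref{A} is a counterpart of the exhaustion theorems of Kim \cite{Ki} and Fintzen \cite{Fi}. Our normal forms follow Babbitt and Varadarajan \cite{BV} and Bremer and Sage \cite{BS}, and the use of a nearest point is in the spirit of Kempf \cite{Ke}. The depth of a smooth module was introduced in \cite{CK}, and Yang \cite{Y1} developed Moy-Prasad theory for categories with a loop group action. An induction of such categories from twisted Levi subgroups is announced in \cite{Y2}; we do not use it. The main obstacle to the $p$-adic argument is that positive modes need not have eigenvectors. We overcome it by adjoining transcendental eigenvalues, together with the derivatives with respect to them.

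We write $\N$ and $\Z_+$ for the positive and the nonnegative integers, and $h^\vee$ for the dual Coxeter number. Tensor products are over $\C$ unless another field is indicated.

\section{Affine Lie algebras, connections and smooth modules}

\subsection{Affine Lie algebras over extension fields}
Let $\h$ be a Cartan subalgebra of $\g$, $(\cdot|\cdot)$ the normalized invariant form, and $G$ the adjoint group. A $\hg$-module is {\bf smooth} if each vector is killed by $\g\ot t^m\C[t]$ for some $m$. Let $\CC$ be the category of smooth modules on which $K$ acts by $\kappa$. By Dixmier's form of Schur's lemma, every irreducible $\hg$-module has a level.

Let $\Omega$ be an algebraic closure of $\C(x_1,x_2,\dots)$ and $\Gamma=\Aut(\Omega/\C)$. The letter $\K$ always denotes a subfield of $\Omega$ finitely generated over $\C$. It is the fixed field of $\Aut(\Omega/\K)$, and each $\C$-embedding $\K\to\Omega$ extends to an element of $\Gamma$.

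Put $\GG=\g\ot\Omega((t))$, and let $\langle a,b\rangle$ be the constant term of $(a|b)$. Let $\hG=\GG\oplus\Omega\one$ be the central extension with cocycle $\kappa\langle t\frac{da}{dt},b\rangle$. Define $\GG_\K$ and $\hG_\K$ in the same way over $\K$. A subspace is \emph{open} if it contains some $\g\ot t^m\Omega[[t]]$.

Let $D_\K=\K\langle\p_1,\dots,\p_n\rangle$ be the ring of differential operators of $\K$ over $\C$. Let $\CC_\K$ be the category of objects of $\CC$ with a commuting action of $D_\K$. It is a Grothendieck category. The Lie algebra $\Der\K\ltimes\hG_\K$ acts on its objects, with $\one$ acting as the identity. For $\M\in\CC_\K$ put
$$I_j(\M)=\mathrm{Tor}_j^{D_\K}(\omega_\K,\M)\in\CC,\qquad I(\M)=I_0(\M),$$
where $\omega_\K$ is the right module of top degree forms. For any transcendence basis, $I_\bullet(\M)$ is the homology of the Koszul complex of $\p_1,\dots,\p_n$ on $\M$.

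\subsection{Valuations and gradings}\label{val}
For $y\in\h_\R$ the derivation $\delta_y=\td+\ad y$ of $\GG$ has eigenvalue $\alpha(y)+k$ on $\g_\alpha t^k$, where $\alpha$ is a root or $0$. Let $v_y(a)$ be the least eigenvalue occurring in $a$.

The valuations $v_y$ and their conjugates under $G(\Omega((t)))$ are the Moy-Prasad valuations of the points of the Bruhat-Tits building \cite{MP,KP}. The building is a complete CAT(0) space whose apartments are the conjugates of $\h_\R$. Any two points lie in an apartment, and the stabilizer of a point is transitive on the apartments through it. The group $\Gamma$ acts by isometries and fixes the point $o=0\in\h_\R$. We scale the metric so that the roots have norm at most $1$. Then $|v_y-v_z|\le\dist(y,z)$. If $v_y(b)>0$, then $\exp b$ is an element of $G(\Omega((t)))$ fixing $y$.

For an $\Omega$-linear operator $T$ on $\GG$ put $v_y(T)=\inf_{a\ne0}(v_y(Ta)-v_y(a))$. If this is not $-\infty$, the matrix coefficients of $T$ show that
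\begin{equation}\label{opval}
v_y(T)=\min_\gamma(\gamma(y)+k_\gamma),\qquad y\in\h_\R.
\end{equation}
Here $\gamma$ runs over the differences of weights of $\g$, and $k_\gamma\in\Z\cup\{\infty\}$. So $y\mapsto v_y(T)$ is concave and $2$-Lipschitz on the building.

A \emph{grading at $gy$} is a derivation $\delta=g\delta_yg^{-1}$ with $g\in G(\Omega((t)))$. Given $\delta$, subscripts such as $\GG_j$ and $\GG_{\ge j}$ refer to its eigenvalues. The form $\langle\ ,\ \rangle$ pairs $\GG_j$ perfectly with $\GG_{-j}$.

For $\delta=\delta_y$, evaluation at $t=1$ identifies each $\GG_j$ with an eigenspace of $\exp(2\pi i\ad y)$ in $\g\ot\Omega$. So the usual facts on graded Lie algebras \cite{V} apply. The Jordan components of $X\in\GG_j$ lie in $\GG_j$. If $\ZZ$ is the centralizer of commuting homogeneous semisimple elements and $0\ne X\in\ZZ_j$ is nilpotent, then $X$ belongs to an $\mathfrak{sl}_2$-triple with neutral element $h\in\ZZ_0$, so that $[h,X]=2X$. An inner automorphism of $\GG_0$ takes $h$ into $\h_\R$. Hence for real $\epsilon$ the derivation $\delta+\epsilon\ad h$ is a grading at a point which tends to $y$ as $\epsilon\to0$.

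\subsection{Cells and their modules}
A {\bf connection} is an expression $\nabla=\kappa\td+A$ with $A\in\GG$. We regard it as the derivation $\kappa\td+\ad A$ of $\GG$, so $G(\Omega((t)))$ acts on connections by conjugation. For $a\in\GG$ put $a_\nabla=a-\langle A,a\rangle\one\in\hG$. Then
\begin{equation}\label{bracket}
[a_\nabla,b_\nabla]=[a,b]_\nabla+\langle\nabla a,b\rangle\one .
\end{equation}

A {\bf cell} is a coset $\tau=\nabla+\kk^\perp$, where $\kk\subset\GG$ is an open subalgebra on which some $v_y$ is positive, and $\langle\nabla\kk,\kk\rangle=0$. By \eqref{bracket},
$$\kk_\tau=\{a_\nabla\mid a\in\kk\}$$
is a subalgebra of $\hG$. It depends only on $\tau$ and determines $\tau$. Since $\kk^\perp+\kk'^\perp=(\kk\cap\kk')^\perp$, for two cells we have
\begin{equation}\label{disjoint}
\tau\cap\tau'=\emptyset\iff\one\in\kk_\tau+\kk_{\tau'}.
\end{equation}

The space $\kk_\tau$ is a point of a finite-dimensional Grassmannian. So it has a smallest field of definition $\C(\tau)$, and the stabilizer of $\tau$ in $\Gamma$ is $\Aut(\Omega/\C(\tau))$. When $\K\supset\C(\tau)$ is given, we also write $\kk_\tau$ for the $\K$-form of $\kk_\tau$.

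For $Z\in\CC_\K$ let $\Wh_\tau Z$ be the space of vectors killed by a power of each element of $\kk_\tau$. Let $\CC_{\K,\tau}$ be the subcategory defined by $\Wh_\tau Z=Z$, and put $\CC_\tau=\CC_{\C(\tau),\tau}$. Let $H^i(\kk_\tau,Z)$ be the cohomology of the Chevalley complex $\Lambda^\bullet\kk_\tau^*\ot_\K Z$, where $\kk_\tau^*$ is the continuous dual. It commutes with direct sums, directed unions and extension of $\K$.

\begin{lem}\label{Wh}
Let $Z\in\CC_\K$.
\begin{enumerate}[(1)]
\item $\Wh_\tau Z$ is a subobject of $Z$. Each of its vectors is killed by all sufficiently long products of elements of $\kk_\tau$.
\item The derived functors $R^i\Wh_\tau Z$ vanish for all $i\le k$ if and only if $H^i(\kk_\tau,Z)=0$ for all $i\le k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $a\in\kk_\tau$ and $b\in\Der\K\ltimes\hG_\K$, the elements $(\ad a)^jb$ tend to zero $t$-adically. By smoothness and the formula $a^kb=\sum_j\binom kj((\ad a)^jb)a^{k-j}$, the generalized kernel of $a$ is a subobject. A vector of $\Wh_\tau Z$ is killed by an open ideal of $\kk_\tau$. By the PBW theorem it generates a finite-dimensional $\kk_\tau$-module, and Engel's theorem applies.

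(2) Induction from smooth $\kk_\tau$-modules to $\CC_\K$ is exact. So an injective object of $\CC_\K$ is an injective smooth $\kk_\tau$-module. Its invariants under any open ideal are injective over the quotient, and so its higher cohomology vanishes.

Apply $\Wh_\tau$ to an injective resolution of $Z$. We get a complex $J$ of injective objects of $\CC_{\K,\tau}$, and $J^{\kk_\tau}$ computes $H^\bullet(\kk_\tau,Z)$. If $J$ is exact in degrees below $k$, then it splits in these degrees. Then $H^i(\kk_\tau,Z)=0$ for $i<k$, and $H^k(\kk_\tau,Z)=H^k(J)^{\kk_\tau}$. By (1), the last space vanishes only if $H^k(J)=0$.
\end{proof}

For $P\in\CC$ put
$$e_{\K,\tau}(P)=\inf\{i\mid H^i(\kk_\tau,\K\ot P)\ne0\}-\mathrm{trdeg}_\C\K,\qquad e_\tau=e_{\C(\tau),\tau}.$$

A class of objects \emph{detects} one of our categories if every nonzero object has a nonzero subobject which embeds in a member of the class. By transfinite induction, every object then has a well-ordered ascending filtration whose successive quotients embed in members of the class.

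\subsection{Refinement of cells}
Let $\tau=\nabla+\kk^\perp$ be a cell. Let $\kk'\supset\kk$ be a subalgebra defined over $\C(\tau)$ with $[\kk',\kk']\subset\kk$. Suppose that every coset $\tau'\subset\tau$ of $\kk'^\perp$ is a cell and satisfies $\C(\tau')\supset\C(\tau)$. We call the family of these cosets a {\bf refinement} of $\tau$.

\begin{lem}\label{refine}
For a refinement $\{\tau'\}$ of $\tau$ there are exact functors $\pi:\CC_{\tau'}\to\CC_\tau$, commuting with directed unions, such that:
\begin{enumerate}[(a)]
\item $I_j(\pi\M')\cong I_j(\M')$ for all $j$;
\item the objects $\pi\M'$, for all $\tau'$ and all $\M'\in\CC_{\tau'}$, detect $\CC_\tau$;
\item $e_\tau(P)=\min_{\tau'}e_{\tau'}(P)$ for all $P\in\CC$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a basis $a_1,\dots,a_k$ of $\kk'$ modulo $\kk$, defined over $\C(\tau)$. The cells $\tau'$ correspond to the points $(c_i)\in\Omega^k$, with
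$$\kk_{\tau'}=\kk_\tau+\textstyle\sum_i\Omega(a_i-c_i\one),\qquad \C(\tau')=\C(\tau)(c_1,\dots,c_k).$$
We adjoin the $a_i$ one at a time. All assertions are stable under composition; for (b) use the filtration above. So it is enough to compare $\CC_{\K,\tau}$ with the categories $\CC_{\K(c),\tau'}$, where $c\in\Omega$,
$$\kk_{\tau'}=\kk_\tau+\Omega(a-c\one),\qquad a\in\GG_\K,\qquad [a,\kk_\tau]\subset\kk_\tau .$$

(a) If $c$ is algebraic over $\K$, let $\pi$ be restriction of scalars. If $c$ is transcendental, then $[\p_c,a-c]=-1$ and $a-c$ is locally nilpotent on $\M'$. Kashiwara's lemma \cite[\S1.6]{HTT} gives
\begin{equation}\label{kash}
\M'=\textstyle\bigoplus_{j\ge0}\p_c^j\ker(a-c).
\end{equation}
So $\p_c$ is injective, and we put $\pi\M'=\M'/\p_c\M'$. In both cases $\pi$ is exact, commutes with directed unions and satisfies (a).

(b) Let $0\neq\M\in\CC_{\K,\tau}$. Suppose first that $\M$ has $\K[a]$-torsion. Choose an irreducible polynomial $p$ for which the generalized kernel $\M_p$ of $p(a)$ is nonzero, and a root $c$ of $p$. Over the splitting field of $p$, the space $\M_p$ is a sum of generalized eigenspaces of $a$. They are subobjects by the proof of Lemma \ref{Wh}(1), and the Galois group permutes them transitively. Hence $\M_p$ is a subobject, and it projects injectively to the generalized $c$-eigenspace $\M'\subset\K(c)\ot_\K\M_p$. This eigenspace lies in $\CC_{\K(c),\tau'}$.

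Now suppose that $\M$ is torsion free over $\K[a]$, and take $c$ transcendental. Let $b\in\Der\K\ltimes\hG_\K$ act on the space of polynomials $\M[u]$ by $b(u)=\exp(u\ad a)b$. This is well defined by smoothness, and it makes $\M[u]$ an object of $\CC_{\K,\tau}$ because $[a,\kk_\tau]\subset\kk_\tau$. Let $c$ act by $a-\frac{d}{du}$ and $\p_c$ by $u$. These two operators commute with every $b(u)$, and $[\p_c,c]=1$. Also $a-c=\frac d{du}$ is locally nilpotent. Therefore
$$\M'=\K(c)\ot_{\K[c]}\M[u]\in\CC_{\K(c),\tau'}.$$
The kernel of $a-c$ on $\M'$ is $\K(a)\ot_{\K[a]}\M$, which contains $\M$. By \eqref{kash}, the morphism $\M=\M[u]/u\M[u]\to\pi\M'$ is injective.

(c) Put $H^i=H^i(\kk_\tau,\K\ot P)$, a $\K[a]$-module. The Hochschild-Serre sequence shows that $H^i(\kk_{\tau'},\K(c)\ot P)$ is an extension of the kernel of $a-c$ on $\K(c)\ot_\K H^i$ by its cokernel on $\K(c)\ot_\K H^{i-1}$. If all $H^i$ vanish, both sides of (c) are infinite. Otherwise let $H^k$ be the first nonzero one.

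For algebraic $c$, the new cohomology starts in degree at least $k$. Equality holds for some such $c$ if $H^k$ has torsion. For transcendental $c$, the operator $a-c$ is injective on $\K(c)\ot_\K H^i$, with cokernel $\K(a)\ot_{\K[a]}H^i$. So the new cohomology starts in degree at least $k+1$, with equality if $H^k$ is not a torsion module. This proves (c).
\end{proof}

\section{Construction of types}

\subsection{Normal forms}
We use the classical slope decomposition of a connection $\nabla$ on the $\Omega((t))$-vector space $\GG$, see \cite[\S2]{Ka}. It is a canonical decomposition $\GG=\bigoplus_{s\ge0}\GG(s)$ into $\nabla$-stable $\Omega((t))$-subspaces, inherited by every $\nabla$-stable $\Omega((t))$-subspace. For $s>0$ and $0\ne a\in\GG(s)$ one has $v_o(\nabla^ka)=-ks+O(1)$. For $a\in\GG(0)$ the numbers $v_o(\nabla^ka)$ are bounded below. The \emph{slopes}, that is, the $s$ with $\GG(s)\ne0$, lie in $\frac1{N_0}\Z$, where $N_0=(\dim\g)!$. For $\kappa=0$ this is just the decomposition by the pole orders of the eigenvalues of $\ad A$. Put $\LL(s)=\bigoplus_{s'\le s}\GG(s')$, and let $p_s$ be the projection onto $\LL(s)$.

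Let $r\ge0$ be real. A {\bf normal form} of $\nabla$ at $(y,r)$ is a finite sum
\begin{equation}\label{nf}
\nabla=\kappa\delta+\sum_{s>r}Q_s+Y,
\end{equation}
where $\delta$ is a grading at $y$, the $Q_s\in\GG_{-s}$ are commuting semisimple elements, and $Y\in\GG_{\ge-r}$ commutes with all $Q_s$. Let $B_r(\nabla)$ be the set of points $y$ at which such a form exists. It increases with $r$.

Given \eqref{nf}, let $\ZZ^s$ be the centralizer of the $Q_{s'}$ with $s'>s$. Then $\GG=\ZZ^r\oplus\bigoplus_{s>r}[Q_s,\ZZ^s]$ is an orthogonal decomposition, stable under $\delta$ and $\nabla$. The operator $\nabla$ lowers $v_y$ by exactly $s$ on $[Q_s,\ZZ^s]$, and by at most $r$ on $\ZZ^r$. Hence
\begin{equation}\label{slopes}
\LL(s)=\ZZ^s\quad(s\ge r),\qquad\GG(s)=[Q_s,\ZZ^s]\quad(s>r).
\end{equation}

\begin{lem}\label{hensel}
Let $s,j>0$, let $\delta$ be a grading, and let $Q_{s'}\in\GG_{-s'}$, $s'\ge s$, be commuting semisimple elements, almost all zero. Write $\ZZ^s=\ZZ\oplus\MM$, where $\ZZ$ and $\MM$ are the kernel and the image of $\ad Q_s$ on $\ZZ^s$. Let $\nabla=\kappa\delta+\sum_{s'\ge s}Q_{s'}+Y$, where $Y\in\ZZ_{\ge-s}$ has nilpotent component $X$ in degree $-s$. Then for every $m\in\MM_{\ge j-s}$ there is $g\in\exp\ZZ^s_{\ge j}$ with
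$$g(\nabla+m)g^{-1}\in\nabla+\ZZ_{\ge2j-s}.$$
\end{lem}

\begin{proof}
The operator $\ad(Q_s+X)$ is bijective on $\MM$. Choose $b\in\MM_j$ such that $[Q_s+X,b]$ is the component of $m$ in degree $j-s$. Modulo $\ZZ^s_{\ge2j-s}$, conjugation by $\exp b$ replaces $m$ with $m-\nabla b\in\MM_{>j-s}$. Absorb the $\ZZ$-component of the error in $Y$, which does not change $X$, and repeat with a larger $j$. The set of degrees is discrete, so the process converges.
\end{proof}

For $r>0$, a \emph{refined form} at $(y,r)$ is an expression $\nabla=\kappa\delta+\sum_{s\ge r}Q_s+Y$ which satisfies the conditions of \eqref{nf} with $Q_r$ included, and in which the component $X$ of $Y$ in degree $-r$ is nilpotent.

\begin{lem}\label{lower}
Let $r>0$ and $y\in B_r(\nabla)$. Then $\nabla$ has a refined form at $(y,r)$. For any refined form, \eqref{slopes} holds with $r$ replaced by any $r'<r$ close to $r$. Moreover, $\dist(y,B_{r'}(\nabla))\to0$ as $r'\to r$.
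\end{lem}

\begin{proof}
In a normal form, let $Q_r$ be the semisimple part of the component of $Y$ in degree $-r$. Lemma \ref{hensel}, with $s=r$ and small $j$, gives a refined form of $g\nabla g^{-1}$ for some $g$ fixing $y$. Conjugating back gives one of $\nabla$.

Given a refined form, choose $h\in\GG_0$ as in Subsection \ref{val}, commuting with all $Q_s$ and with $[h,X]=2X$. Take $h=0$ if $X=0$. For small $\epsilon>0$,
$$\nabla=\kappa(\delta+\epsilon\ad h)+\sum_{s\ge r}Q_s+(Y-\kappa\epsilon h)$$
is a normal form at $(y_\epsilon,r-2\epsilon)$, where $y_\epsilon\to y$. The remaining assertions follow.
\end{proof}

\begin{lem}\label{convex}
We have $B_r(\nabla)=\{y\mid v_y(\nabla p_s)\ge-s\text{ for all }s\ge r\}$. In particular, $B_r(\nabla)$ is closed and convex, and it equals $\bigcap_{r'>r}B_{r'}(\nabla)$.
\end{lem}

\begin{proof}
The inclusion $\subset$ follows from \eqref{slopes}. Conversely, let $y$ satisfy the inequalities. We have $y\in B_s(\nabla)$ for large $s$. There is a least such $s\ge r$, because $v_y$ has discrete values. Suppose $s>r$, and take a refined form at $(y,s)$. Then $X\ne0$ by minimality. By Lemma \ref{lower}, the element $h$ in its proof lies in $\LL(s')$ for some $s'$ with $r<s'<s$. But $v_y(h)=0$, and $\nabla h$ has leading term $-2X$ of degree $-s$. This contradicts $v_y(\nabla p_{s'})\ge-s'$.

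The last assertions follow from \eqref{opval} and the fact that $p_s=p_r$ for $s>r$ close to $r$.
\end{proof}

\begin{lem}\label{nearest}
For every $r\ge0$ the set $B_r(\nabla)$ is nonempty, and its point $y_r=y_r(\nabla)$ nearest to $o$ depends continuously on $r$. There are a multiple $N_1$ of $N_0$ and a finite set $C\subset\mathbb Q$, depending only on $\g$, such that $v_{y_r}$ takes its values in $\frac1{N_1}\Z+rC$.
\end{lem}

\begin{proof}
The projection $p_r$ is constant on each interval $k/N_0\le r<(k+1)/N_0$. By \eqref{opval} and Lemma \ref{convex}, for $r$ in such an interval and $y\in\h_\R$, the condition $y\in B_r(\nabla)$ is a finite system of inequalities
$$\gamma(y)+\varepsilon r\ge c,\qquad \varepsilon\in\{0,1\},\quad c\in\tfrac1{N_0}\Z.$$
The left sides belong to a finite set of rational linear forms depending only on $\g$. Cramer's rule now gives $N_1$ and $C\ni0$ with two properties. First, the least $r\ge0$ with $B_r(\nabla)\cap\h_\R\ne\emptyset$ exists and lies in $\frac1{N_1}\Z$. Second, all roots take values in $\frac1{N_1}\Z+rC$ at the point of $B_r(\nabla)\cap\h_\R$ nearest to $0$, since this point is the projection of $0$ to the affine hull of a face.

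Apply the first property to all conjugates of $\nabla$. It shows that there is a least $r\ge0$ with $B_r(\nabla)\ne\emptyset$, and this $r$ is $0$ by Lemma \ref{lower}. So $y_r$ exists and is unique, the building being a complete CAT(0) space. An element fixing $o$ moves $y_r$ into $\h_\R$, and the second property gives the values of $v_{y_r}$.

For $r\le r'$, the CAT(0) inequality for the projection to $B_{r'}(\nabla)$ gives
$$\dist(y_r,y_{r'})^2\le\dist(o,y_r)^2-\dist(o,y_{r'})^2.$$
Together with Lemma \ref{lower}, this proves continuity from the left. It also shows that $y_{r'}$ converges as $r'$ decreases to $r$. The limit lies in $B_r(\nabla)$ and is no farther from $o$ than $y_r$. So it equals $y_r$.
\end{proof}

\subsection{Partitions of the set of connections}
Fix $\nabla$ and $r\ge0$. Write $a\in\GG$ as $a=a_r+\sum_{s>r}a_s$, with $a_r\in\LL(r)$ and $a_s\in\GG(s)$. Define
$$w_r(a)=\min_{s\ge r}\big(v_{y_r}(a_s)-s/2\big),\qquad
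\kk_r(\nabla)=\{w_r>0\},\qquad\jj_r(\nabla)=\{w_r\ge0\}.$$
By \eqref{slopes}, the $\LL(s)$ are subalgebras and the decomposition is orthogonal and graded. Hence, for $s\ge s'\ge r$,
\begin{equation}\label{w}
\begin{gathered}
w_r([a_s,b_{s'}])\ge w_r(a_s)+w_r(b_{s'})+s'/2,\\
\langle\nabla a,b\rangle=0\quad\text{if}\quad w_r(a)+w_r(b)>0.
\end{gathered}
\end{equation}
So $\tau_r(\nabla)=\nabla+\kk_r(\nabla)^\perp$ is a cell. For $r>0$ we also get $[\jj_r,\jj_r]\subset\kk_r$. Let $\PP_r$ be the set of all cells $\tau_r(\nabla)$.

\begin{prop}\label{partition}
There is a multiple $N$ of $N_0$, depending only on $\g$, such that the following holds for every interval $J=(k/N,(k+1)/N)$, $k\in\Z_+$.
\begin{enumerate}[(1)]
\item The algebra $\kk_{r'}(\nabla)$ is the same for all $r'\in J$. It lies between $\kk_r(\nabla)$ and $\jj_r(\nabla)$ if $r$ is an endpoint of $J$.
\item For $r>0$, the set $\PP_r$ is a $\Gamma$-stable partition of the set of connections. The point $y_r$ and the set of slopes greater than $r$ are constant on each cell.
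\item Let $r>0$ be an endpoint of $J$, $r'\in J$ and $\tau\in\PP_r$. Then the cells of $\PP_{r'}$ which meet $\tau$ form a refinement of $\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Fix $r\ge0$, and let $r'$ be close to $r$. If $r'>r$, then $w_r$ and $w_{r'}$ use the same decomposition. If $r'<r$, then $\LL(r)=\LL(r')\oplus\GG(r)$ is graded at $y_r$ by Lemma \ref{lower}. In both cases
$$|w_r-w_{r'}|\le\dist(y_r,y_{r'})+|r-r'|/2,$$
which tends to zero. Since $w_r$ has discrete values, $\kk_r\subset\kk_{r'}\subset\jj_r$ for $r'$ close to $r$.

Suppose $\kk_{r'}\ne\kk_r$ for some $r'$ arbitrarily close to $r$. For these $r'$, the function $w_{r'}$ takes arbitrarily small positive values. They have the form $m+cr'$, with $m\in\frac1{2N_1}\Z$ and $c\in C\cup(C-\frac12)$. The corresponding numbers $m+cr$ are small and lie in a discrete set, so eventually $m+cr=0$. Then $c\ne0$, and $r=-m/c$ lies in $\frac1N\Z$ for a suitable $N$. Thus $\kk_r$ is locally constant outside $\frac1N\Z$, and (1) follows.

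(2), (3) Let $r>0$ and $\nabla'\in\tau_r(\nabla)$. We claim that
\begin{equation}\label{local}
y_{r'}(\nabla')=y_{r'}(\nabla),\qquad\kk_{r'}(\nabla')=\kk_{r'}(\nabla)
\end{equation}
for all $r'$ in a neighborhood of $r$.

Take a refined form of $\nabla$ at $(y,r)$, where $y=y_r(\nabla)$. Then
$$\kk_r^\perp=\LL(r)_{\ge-r/2}\oplus\bigoplus_{s>r}\GG(s)_{\ge-s/2}.$$
Apply Lemma \ref{hensel} with $j=s/2$ for each $s\ge r$ with $Q_s\ne0$, in decreasing order. Each step removes the $\GG(s)$-component of $\nabla'-\nabla$ and changes the lower components only in nonnegative degrees. Since $\LL(s)_{\ge s/2}\subset\jj_r$, we obtain $g\in\exp\jj_r$ such that
$$\nabla''=g\nabla'g^{-1}=\nabla+b,$$
where $v_y(b)\ge-r/2$ and $b$ commutes with all $Q_s$, $s\ge r$.

So $\nabla''$ has a refined form with the same $\delta$ and $Q_s$. By Lemma \ref{lower}, there is $\eta\in(0,r/4)$ such that $\nabla''$ and $\nabla$ have the same projections $p_s$ for $s>r-\eta$, and these are homogeneous of degree zero. Let $O$ be the open ball of radius $r/8$ about $y$. For $z\in O$ and $s>r-\eta$ we have $v_z((\ad b)p_s)\ge-3r/4\ge-s$. Also $g$ fixes $O$ pointwise. By Lemma \ref{convex},
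$$B_{r'}(\nabla')\cap O=B_{r'}(\nabla'')\cap O=B_{r'}(\nabla)\cap O,\qquad r'>r-\eta.$$
For $r'$ near $r$ we have $y_{r'}(\nabla)\in O$. A local minimum of $\dist(o,\cdot)$ on a convex set is global, so the first equality in \eqref{local} holds. Hence $\kk_{r'}(\nabla')=g^{-1}\kk_{r'}(\nabla)$. Since $[\jj_r,\jj_r]\subset\kk_r$, the element $g$ preserves every subspace between $\kk_r$ and $\jj_r$. This proves \eqref{local}.

Taking $r'=r$ gives (2), because all constructions commute with $\Gamma$ and $\nabla'$ is conjugate to $\nabla''$.

In the situation of (3), part (1) and \eqref{local} show that $\kk'=\kk_{r'}(\nabla)$ is the same for all $\nabla\in\tau$, and that $[\kk',\kk']\subset\kk_r\subset\kk'$. The stabilizer of $\tau$ in $\Gamma$ fixes $\kk'$, so $\kk'$ is defined over $\C(\tau)$. An element of $\Gamma$ fixing a cell $\tau'\subset\tau$ fixes $\tau$, by (2). So $\C(\tau')\supset\C(\tau)$.
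\end{proof}

A {\bf type} is a cell of $\PP_r$ with $0<r<1/N$. We fix a set $\T$ of representatives of the $\Gamma$-orbits of types. Types in one orbit have equivalent categories $\CC_\tau$, and they give the same modules $I(\M)$ and the same numbers $e_\tau(P)$.

\section{Embedding and isomorphism}

In this section the level is arbitrary.

\subsection{Reduction to types}
Call a cell $\tau$ \emph{good} if $I_j=0$ on $\CC_\tau$ for all $j>0$, and $e_\tau(P)\ge0$ for all $P\in\CC$. Cells defined over $\C$ are good.

\begin{lem}\label{good}
Every cell of $\PP_r$, $r>0$, is good.
\end{lem}

\begin{proof}
We first show that in a refinement $\tau$ is good if and only if all $\tau'$ are good. By Lemma \ref{refine}(a),(c), it remains to prove that $I_j=0$ on $\CC_\tau$ for $j>0$ when all $\tau'$ are good. Otherwise take the largest $j$ for which this fails. Then $I_j$ is left exact on $\CC_\tau$, commutes with directed unions, and vanishes on a detecting class. So it vanishes, a contradiction.

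By Proposition \ref{partition}(3), we may assume $r\in\frac1N\N$. Moreover, $\tau\in\PP_r$ is good as soon as $\tau_{r+1/N}(\nabla)$ is good for all $\nabla\in\tau$. Let $s$ be the largest slope of $\nabla\in\tau$, and put
$$\rho_r(\tau)=\max(s-r,0)+2\dist(o,y_r(\nabla)).$$
This depends only on $\tau$. We claim that
$$\rho_{r+1/N}(\tau_{r+1/N}(\nabla))\le\max(\rho_r(\tau)-1/N,\,0).$$
If $s>r$, the first summand drops by $1/N$ and the second does not increase. If $s\le r$, then $B_{r'}(\nabla)=\{y\mid v_y(\nabla)\ge-r'\}$ for $r'\ge r$, and the claim holds because $v_y(\nabla)$ is $2$-Lipschitz.

By induction on $\lceil N\rho_r(\tau)\rceil$, we are reduced to $\rho_r(\tau)=0$. Then $\kk_r=\{v_o>r/2\}$, and $\nabla=\kappa\td+A$ with $v_o(A)\ge-r$. So $\tau$ belongs to a refinement of the cell $\kappa\td+\{v_o>r\}^\perp$, which is defined over $\C$.
\end{proof}

In particular, $I$ is exact on each of these categories $\CC_\tau$.

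\begin{lem}\label{exist}
Let $0\ne P\in\CC$.
\begin{enumerate}[(1)]
\item A nonzero submodule of $P$ embeds in $I(\M)$ for some $\tau\in\T$ and $\M\in\CC_\tau$.
\item We have $e_\tau(P)=0$ for some $\tau\in\T$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove both statements for each $\PP_r$, $r\in\frac1{2N}\N$, by descending induction. The cell $\tau=\tau_r(\kappa\td)$ is defined over $\C$ and has $\kk_\tau=\{v_o>r/2\}$. For large $r$ we have $P^{\kk_\tau}\ne0$, so both statements hold, with $\M=\Wh_\tau P$. Each further step passes from a cell to its refinement, or from a member of a refinement to the cell refined.

In the first case, $\M$ has a well-ordered filtration whose quotients embed in objects $\pi\M'$. By exactness, $I(\M)$ has one whose quotients embed in modules $I(\M')$. Intersecting the given submodule with the first term which it meets, we get (1). Statement (2) follows from Lemma \ref{refine}(c).

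In the second case, $I(\M')\cong I(\pi\M')$ and $0\le e_\tau(P)\le e_{\tau'}(P)=0$.
\end{proof}

\subsection{Orthogonality}
For $\tau\in\T$, with $\K=\C(\tau)$ and $n=n(\tau)$, define
$$\Phi_\tau:\CC\to\CC_\tau,\qquad\Phi_\tau(P)=R^n\Wh_\tau(\K\ot P).$$
The lower derived functors vanish by Lemmas \ref{Wh}(2) and \ref{good}. So $\Phi_\tau$ is left exact, and $\Phi_\tau(P)\ne0$ if and only if $H^n(\kk_\tau,\K\ot P)\ne0$.

\begin{lem}\label{orth}
Let $\tau,\tau'\in\T$ and $\M\in\CC_\tau$. Then $\Phi_\tau I(\M)\cong\M$, naturally in $\M$, and $\Phi_{\tau'}I(\M)=0$ if $\tau'\ne\tau$.
\end{lem}

\begin{proof}
Put $\K=\C(\tau)$, $\K'=\C(\tau')$ and $S=\K'\ot\K$. The ring $S$ is regular and Noetherian, of dimension $\min(n(\tau),n(\tau'))$. Its Cousin complex is a resolution of $S$ by $D_{\K'}\ot D_\K$-modules. The $i$-th term is the direct sum of the local cohomology modules $C_\fq=H^i_\fq(S_\fq)$ over the primes $\fq$ of height $i$.

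Each $C_\fq\ot_\K\M$ is an object of $\CC_\tau$ with a commuting action of $D_{\K'}$. Applying the exact functor $I$, we obtain a finite resolution of $\K'\ot I(\M)$ in $\CC_{\K'}$ whose terms are direct sums of the modules $Z_\fq=I(C_\fq\ot_\K\M)$.

Fix $\fq$, and embed its residue field $\F$ in $\Omega$ over $\K'$. The resulting embedding of $\K$ is the restriction of some $\sigma\in\Gamma$. If $\sigma\tau=\tau'$, then $\tau'=\tau$ and $\sigma$ is the identity on $\K$. In that case $\fq$ is the diagonal ideal $\Delta$.

Otherwise the types $\sigma\tau$ and $\tau'$ are disjoint. By \eqref{disjoint}, there is $a\in\kk_{\tau'}$, defined over $\F$, with $a-\one\in\kk_{\sigma\tau}$. On the Chevalley complex of $\kk_{\tau'}$ with coefficients in $\F\ot_\K\M$, the element $a$ acts as the identity plus a locally nilpotent operator. This action is homotopic to zero by Cartan's formula, so the complex is exact. The $S$-module $C_\fq$ has an ascending filtration with quotients $\F$. Hence $H^\bullet(\kk_{\tau'},C_\fq\ot_\K\M)=0$. By Lemma \ref{good}, the Koszul complex is a finite resolution of $Z_\fq$ by sums of copies of $C_\fq\ot_\K\M$. So $H^\bullet(\kk_{\tau'},Z_\fq)=0$. By Lemma \ref{Wh}(2), all $R^i\Wh_{\tau'}$ vanish on direct sums of such modules $Z_\fq$.

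This proves the lemma for $\tau'\ne\tau$. For $\tau'=\tau$, the only remaining summand is $Z_\Delta$, in the top degree $n$. So $\Phi_\tau I(\M)\cong\Wh_\tau Z_\Delta$. Finally, $C_\Delta\ot_\K\M$ is the $D$-module direct image of $\M$ under the diagonal embedding, and $I$ is the direct image under the first projection. The composite of the two maps is the identity, so $Z_\Delta\cong\M$, see \cite[\S1.5]{HTT}. This isomorphism is natural, and therefore commutes with $\hg$.
\end{proof}

\begin{thm}\label{main}
Let $\tau\in\T$ and $\M\in\CC_\tau$. If $\M$ is uniform, then so is $I(\M)$. Both assertions of Theorem \ref{A} hold, and the object attached to an irreducible module $M$ is $\Phi_\tau(M)$.
\end{thm}

\begin{proof}
Let $0\ne P\subset I(\M)$. By left exactness and Lemma \ref{orth}, we have $\Phi_\tau P\subset\M$, and $\Phi_{\tau'}P=0$ for $\tau'\ne\tau$. By Lemma \ref{exist}(2), $\Phi_\tau P\ne0$. In particular, $P$ determines $\tau$ by the cohomological condition of Theorem \ref{A}.

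A left exact functor preserves intersections of two subobjects. Hence $I(\M)$ is uniform if $\M$ is. For the same reason,
\begin{equation}\label{meet}
\Phi_\tau(P\cap I(\NN))=\NN\qquad\text{for every }\NN\subset\Phi_\tau P.
\end{equation}

Let $M$ be irreducible. By Lemma \ref{exist}(1), it lies in some $I(\M)$. If $0\ne\NN\subset\Phi_\tau M$, then $M\cap I(\NN)\ne0$ by \eqref{meet}. So $M\subset I(\NN)$, and then $\NN=\Phi_\tau M$. Thus $\Phi_\tau M$ is irreducible. The uniform module $I(\Phi_\tau M)$ contains $M$, so $M$ is its socle. If $M$ also embeds in $I(\M')$ with $\M'\in\CC_{\tau'}$ irreducible, then $\tau'=\tau$ and $\M'\cong\Phi_\tau M$ by the first paragraph. This proves Theorem \ref{A}(1).

The functor $I$ is exact and faithful, so it preserves equivalence of uniform objects. A common nonzero submodule $P$ of $I(\M)$ and $I(\M')$ gives $\tau=\tau'$ and a common nonzero subobject $\Phi_\tau P$ of $\M$ and $\M'$. So the map in Theorem \ref{A}(2) is injective.

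Finally, let $P$ be uniform. Passing to a submodule, assume $P\subset I(\M)$. For nonzero $\NN_1,\NN_2\subset\Phi_\tau P$, the modules $P\cap I(\NN_i)$ are nonzero by \eqref{meet}. So their intersection is nonzero, and applying $\Phi_\tau$ gives $\NN_1\cap\NN_2\ne0$. Thus $\Phi_\tau P$ is uniform, and $I(\Phi_\tau P)$ is equivalent to $P$ by \eqref{meet}.
\end{proof}

\section{Irreducibility in the noncritical case}

Now let $\kappa\ne-h^\vee$. Fix $\tau\in\T$, put $\K=\C(\tau)$, and choose $\nabla\in\tau$ defined over $\K$.

\subsection{The associated graded algebra}
The slope decomposition of $\nabla$ and the function $w=w_0$ are invariant under $\Aut(\Omega/\K)$. So they are defined over $\K$. The values of $w$, which we call \emph{weights}, lie in $\frac1{2N_1}\Z$. Give $a_\nabla$ the weight $w(a)$ and $\one$ the weight $0$. By \eqref{bracket} and \eqref{w}, this defines a Lie algebra filtration $F^{\ge j}$ of $\hG_\K$. Proposition \ref{partition}(1) gives $F^{>0}\subset\kk_\tau\subset F^{\ge0}$. Put
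$$R^0=U(\gr_0\hG_\K)/(\one-1),\qquad\fu_\tau=\kk_\tau/F^{>0}\subset R^0.$$

To compute $\gr\hG$ over $\Omega$, take a normal form at $(y_0,0)$. Formula \eqref{bracket} is invariant under conjugation, so we may assume $\delta=\delta_y$ with $y\in\h_\R$. Let $q_s$ be the value of $Q_s$ at $t=1$. The values of the homogeneous elements of $\GG(0)$ span the centralizer $\fz\subset\g\ot\Omega$ of all $q_s$. For $s>0$, those of $\GG(s)$ span a $\fz$-module $\fm_s$ with the invariant symplectic form $([q_s,a]|b)$. Let $(\fm,\omega)$ be the orthogonal sum of the $\fm_s$, so that $\g\ot\Omega=\fz\oplus\fm$.

Write $a[j]$ for the symbol of the homogeneous element of weight $j$ with value $a$. After adding constants to the elements $a[0]$, $a\in\fz$, formulas \eqref{bracket} and \eqref{w} give
\begin{equation}\label{gr}
\begin{gathered}
{}[a[i],b[j]]=[a,b][i+j]+\kappa i(a|b)\delta_{i+j,0}\one,\\
[a[i],m[j]]=[a,m][i+j],\qquad[m[i],m'[j]]=\omega(m,m')\delta_{i+j,0}\one,
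\end{gathered}
\end{equation}
for $a,b\in\fz$ and $m,m'\in\fm$. These are the relations of affine currents and symplectic bosons, twisted by an automorphism of $(\fz,\fm,\omega)$ of finite order.

In weight zero we get the reductive algebra $\fl=\gr_0\GG(0)_\K$ acting on a finite-dimensional Heisenberg algebra. Subtracting from each element of $\fl$ the quadratic element of the Weyl algebra with the same action gives
$$R^0\cong U(\fl)\ot_\K\mathcal A_m(\K),\qquad 2m=\textstyle\sum_{s>0}\dim\gr_0\GG(s).$$

We now use the twisted free field and Sugawara constructions, see \cite{KW}. On a smooth module over \eqref{gr}, normally ordered quadratic expressions in the $m[j]$ give operators $q(a)[i]$, $a\in\fz$, with $[q(a)[i],m[j]]=[a,m][i+j]$. They satisfy the affine relations for the form $-\frac12\tr_\fm(\ad a\ad b)$. So the operators
$$a^\flat[i]=a[i]-q(a)[i]$$
commute with all $m[j]$ and satisfy the affine relations for the form $\beta=\kappa(\cdot|\cdot)+\frac12\tr_\fm$. The form
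$$\beta+\tfrac12\tr_\fz=(\kappa+h^\vee)(\cdot|\cdot)$$
is nondegenerate on $\fz$. Hence the Sugawara operator of the currents $a^\flat$ is defined. Adding the energy operator of the bosons, we get an operator $L_0$ with
\begin{equation}\label{L0}
[L_0,x[j]]=-j\,x[j],\qquad x\in\fz\oplus\fm.
\end{equation}

On vectors killed by all modes of positive weight, the $a^\flat[0]$ act through the factor $U(\fl_\Omega)$ of $R^0_\Omega$. On the same vectors $L_0$ acts by a central element $c\in U(\fl_\Omega)$. Let $\fs$ be a Cartan subalgebra of $\fl_\Omega$. Under the Harish-Chandra isomorphism, $c$ is a polynomial on $\fs^*$ of the form
\begin{equation}\label{cas}
c(\lambda)=\frac{(\lambda|\lambda)}{2(\kappa+h^\vee)}+\text{terms of degree at most one}.
\end{equation}

\subsection{Splitting the filtration}
Let $\CC^0$ be the subcategory of $\CC_\K$ on which $F^{>0}$ is locally nilpotent. It equals $\CC_{\K,\tau_0(\nabla)}$ and contains $\CC_\tau$. The {\bf top} $T(\M)$ of $\M\in\CC^0$ is the space of vectors killed by $F^{>0}$. It is nonzero if $\M\ne0$.

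Put $U=U(\hG_\K)/(\one-1)$. Let $J_k\subset U$ be the left ideal generated by the products of elements of $F^{>0}$ of total weight at least $k$. Each vector of an object of $\CC^0$ is killed by some $J_k$. So the topological algebra $\varprojlim U/J_k$ acts on all objects of $\CC^0$. It preserves subobjects and commutes with morphisms.

Choose a topological basis of $\{a_\nabla\mid a\in\GG_\K\}$ adapted to $w$ and ordered by weight. Write PBW monomials as $b_-b_0b_+$, according to the signs of the weights of the factors. The elements of $\varprojlim U/J_k$ are the formal sums of monomials in which each $b_+$ occurs finitely often. Let $\U^{\ge j}$ consist of the sums in which all monomials have weight at least $j$, and let $\U=\bigcup_j\U^{\ge j}$.

By the PBW theorem, $\U$ is a filtered algebra, and $\gr\U$ is the analogous degreewise completion of $U(\gr\hG_\K)/(\one-1)$. The filtration is complete, because a monomial of weight at least $k>0$ lies in $J_k$. Since $w-v_o$ is bounded, each $\p_i$ lowers weights in $\hG_\K$ by a bounded amount. So $\p_i$ extends to a continuous derivation of $\U$, and the ring $\E=\bigoplus_\alpha\p^\alpha\U$ acts on all objects of $\CC^0$.

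\begin{lem}\label{split}
There are subspaces $\U_j$ with $\U^{\ge j}=\U_j\oplus\U^{>j}$ and $\U_i\U_j\subset\U_{i+j}$. There are also elements $\xi_i\in\p_i+\U$ with $[\xi_i,\U_j]\subset\U_j$ and $[\xi_i,\xi_k]\in\U_0$.
\end{lem}

\begin{proof}
The operator $L_0$ is a sum of monomials of weight zero with coefficients in $\Omega$. The relations \eqref{L0} are linear equations over $\K$ for these coefficients, each involving finitely many of them. Apply a $\K$-linear retraction $\Omega\to\K$ to the coefficients of $-L_0$, and lift the result to $E\in\U^{\ge0}$. Then $\ad E$ acts on $\gr_j\U$ by $j$.

By completeness, $\ad E-j$ is bijective on $\U^{>j}$. So the spaces $\U_j=\ker(\ad E-j)$ have the stated properties. Every element of $\U$ is uniquely a convergent sum of components in the $\U_j$.

Write $\p_i(E)=\sum_jx_j$ with $x_j\in\U_j$, and put $\xi_i=\p_i+\sum_{j\ne0}x_j/j$. Then $[\xi_i,E]=x_0$. For $x\in\U_j$ it follows that
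$$(\ad E-j)[\xi_i,x]=-[x_0,x].$$
The right side lies in $\U_j$, while the left side has no component in $\U_j$. So both vanish, and $[\xi_i,x]\in\U_j$. Finally, $[\xi_i,\xi_k]$ lies in $\U$ and its bracket with $E$ lies in $\U_0$. So it belongs to $\U_0$.
\end{proof}

Thus $\bigoplus_j\U_j\cong\gr\U$, and $\gr\hG_\K$ acts on every object of $\CC^0$. Put $\E_j=\bigoplus_\alpha\xi^\alpha\U_j=\U_j\E_0$. The top of a module is the common kernel of the $\U_j$, $j>0$, so it is stable under the ring $\E_0$. Let $R=R_\tau$ be the quotient of $\E_0$ by the ideal of elements which kill all tops.

The functor $T$ is represented by the induced module
$$\mathbb P=\bigoplus_\alpha\p^\alpha(U/UF^{>0})=\bigoplus_\alpha\xi^\alpha(U/UF^{>0}).$$
Replace each basis element of weight $j$ by its component in $\U_j$. This changes the basis $b_-b_0\cdot1$ of $U/UF^{>0}$ by a unitriangular transformation. Hence
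$$\mathbb P=\bigoplus_{j\le0}\E_j\cdot1,\qquad R\cong\E_0\cdot1=\bigoplus_\alpha\xi^\alpha R^0.$$
So $R$ has the form stated in Theorem \ref{B}. For the filtration by order in the $\xi_i$, its graded ring is a polynomial ring over $R^0$. Therefore $R$ is Noetherian.

The module $\mathbb P$ is a graded right $R$-module. For an $R$-module $V$, the object $\mathbb P\ot_RV$ of $\CC^0$ is graded, with $V$ in degree zero. Morphisms $\mathbb P\ot_RV\to\M$ correspond to $R$-linear maps $V\to T(\M)$. The largest subobject contained in the sum of the negative degrees is graded. Let $L(V)$ be the quotient by it. A homogeneous top vector of negative degree generates a subobject lying in negative degrees. Hence
\begin{equation}\label{TL}
T(L(V))=V.
\end{equation}

\subsection{Irreducible objects}
We do not know in advance that $E$ acts locally finitely on an irreducible object. The next lemma makes up for this.

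\begin{lem}\label{separate}
Let $\M\in\CC^0$. Every nonzero $R$-submodule $V'\subset T(\M)$ contains a nonzero $R$-submodule $V$ with $V\cap\sum_{j>0}\U_{-j}V=0$.
\end{lem}

\begin{proof}
Let $Z$ be the center of $R^0$, which is the center of $U(\fl)$. Choose a maximal member $\fp$ of the set of associated primes of the $Z$-module $V'$. Let $V\subset V'$ consist of the vectors killed by a power of $\fp$. It is a nonzero $R$-submodule, since the $\xi_i$ act on $Z$ by derivations. The annihilator of each nonzero vector of $V$ has radical $\fp$.

Suppose $0\ne v\in V\cap\sum_{j>0}\U_{-j}V$. Extend scalars to $\Omega$, and let $\fl_\Omega$ act on $\Omega\ot_\K\M$ through the $a^\flat[0]$. We compute the support of $v$ over the commutative ring $Z_\Omega[L_0]$ in two ways, pulling it back to $\fs^*\times\Omega$. Let $\Sigma\subset\fs^*$ be the zero set of $\fp$. Its irreducible components all have the same dimension. Since $v\in V$, the support is $\{(\lambda,c(\lambda))\mid\lambda\in\Sigma\}$.

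On the other hand, the $\fl_\Omega$-module $\Omega\ot_\K\U_{-j}V$ is a quotient of $W_j\ot_\Omega V_\Omega$. Here $W_j$ is the finite-dimensional span of the monomials of weight $-j$ in the negative modes $a^\flat[i]$ and $m[i]$. The operator $L_0$ acts on it by $j+1\ot c$. We use Kostant's theorem in the form \cite[Theorem 2.5]{BG}. Let $Z_\Omega\ot_\Omega Z_\Omega$ act on $W_j\ot_\Omega V_\Omega$, the first factor diagonally and the second on $V_\Omega$. The theorem says that an element acts by zero if it vanishes at all points $(\lambda+\nu,\lambda)$, where $\lambda\in\fs^*$ and $\nu$ is a weight of $W_j$. So the support of $v$ lies in a finite union of sets
$$\{(\lambda+\nu,\,c(\lambda)+j)\mid\lambda\in\Sigma\},\qquad j>0,$$
where $\nu$ is an integral combination of weights of $\fs$ in $\g\ot\Omega$.

Therefore each component of $\Sigma$ has the form $\Sigma'+\nu$, where $\Sigma'$ is a component on which $c(\lambda+\nu)=c(\lambda)+j$ for some $j>0$. There are finitely many components, so iteration produces a cycle. Adding along the cycle, we get a component $\Sigma'$, an integral combination $\nu$ of weights, and $j>0$ such that
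$$c(\lambda+k\nu)=c(\lambda)+kj,\qquad\lambda\in\Sigma',\ k\in\N.$$
By \eqref{cas}, $(\nu|\nu)=0$. But $\fs$ is the Lie algebra of a torus of $G$, so the form is positive definite on its weight lattice. Hence $\nu=0$ and $j=0$, a contradiction.
\end{proof}

\begin{thm}\label{top}
The maps $\M\mapsto T(\M)$ and $V\mapsto L(V)$ are inverse bijections between the irreducible objects of $\CC_\tau$ and the irreducible $R_\tau$-modules on which $\fu_\tau$ is locally nilpotent. Consequently Theorem \ref{B} holds.
\end{thm}

\begin{proof}
Let $\M\in\CC^0$ be irreducible, and take any $V\subset T(\M)$ as in Lemma \ref{separate}. Then $\M=V\oplus\sum_{j>0}\U_{-j}V$. A nonzero $R$-submodule $V_1\subset V$ also generates $\M$, so $\M=V_1+\sum_{j>0}\U_{-j}V_1$ and $V_1=V$. Thus $V$ is irreducible. The kernel of $\mathbb P\ot_RV\to\M$ is a maximal subobject contained in the sum of the negative degrees. Hence $\M\cong L(V)$, and $T(\M)=V$ by \eqref{TL}.

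Conversely, let $V$ be irreducible. The nonzero cyclic object $\mathbb P\ot_RV$ has an irreducible quotient $\M$, and $V$ embeds in $T(\M)$. Apply Lemma \ref{separate} with $V'=V$. The previous paragraph gives $\M\cong L(V)$, so $L(V)$ is irreducible.

Finally, $V$ generates $L(V)$, and $\kk_\tau$ acts on $V$ through $\fu_\tau$. By Lemma \ref{Wh}(1), $L(V)$ lies in $\CC_\tau$ if and only if $\fu_\tau$ is locally nilpotent on $V$. The assertions on standard modules follow from Theorem \ref{main}, and from $I(L(V))=L(V)$ when $\K=\C$.
\end{proof}

For $\nabla=\kappa\td$ we have $\kk_\tau=\g\ot t\C[[t]]$, $R_\tau=U(\g)$ and $\fu_\tau=0$. Theorem \ref{top} then gives the Frenkel-Zhu correspondence \cite{FZ}. So the positive energy modules account for a single type.

\section{Examples and smooth modules over $\tg$}

\subsection{Affine Lie algebra $A_1^{(1)}$}
Let $\g=\mathfrak{sl}_2$ with standard basis $e,h,f$, and write $x(j)=x\ot t^j$. Suppose that $\nabla$ has a positive slope $s$. Then $s\in\frac12\N$, because $(Q_s|Q_s)$ is a nonzero multiple of $t^{-2s}$. The algebra $\GG(0)=\Omega((t))Q_s$ is abelian and consists of semisimple elements. So $B_r(\nabla)=B_0(\nabla)$ for $r<s$, and $\fu_\tau=0$.

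Let $\kappa\ne-2$. If $s\in\N$, then $\fl$ is one-dimensional and $m\le1$. If $s\notin\N$, then $\fl=0$, and $m=0$ because all degrees lie in $\frac12\Z$. In this case $R_\tau$ is a ring of twisted differential operators on $\C(\tau)$.

\begin{exa}
Let $\widehat M(\varphi)$ be the module of \cite{FGXZ}. It is induced from a character $\varphi$ of the span of $K$, the $h(j)$ with $j\ge0$, the $e(j)$ with $j>n_1$ and the $f(j)$ with $j>n_2$. Put $s=n_1+n_2+1\ge1$. Assume $\varphi(h(s))\ne0$ and $\kappa\ne-2$, so that the module is irreducible by \cite{FGXZ}. Up to spectral flow we may assume $0\le n_2-n_1\le1$. Let $\tau$ be the type of
$$\nabla=\kappa\td+\frac12\sum_{j=1}^s\varphi(h(j))\,h\,t^{-j}.$$
Then $\C(\tau)=\C$. The algebra $\kk_\tau$ is topologically spanned by the $h(j)-\varphi(h(j))\one$ with $j>0$ and the $e(j),f(j)$ with $j>s/2$. It kills the generator $v$, so $\widehat M(\varphi)\cong M(\tau,R_\tau v)$. The module $R_\tau v$ is one-dimensional for odd $s$. For even $s$ it is the Fock module $\C[f(s/2)]v$ over $\C[h]\ot\mathcal A_1(\C)$.
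\end{exa}

\begin{exa}\label{ex2}
In the same family take $n_1=-1$ and $n_2=1$, without spectral flow. Let $x\in\Omega$ be transcendental, and let $\tau$ be the type of $\kappa\td+(\frac12\varphi(h(1))h+xe)t^{-1}$. Then $\C(\tau)=\C(x)$. The algebra $\kk_\tau$ is spanned by $e(1)$, $h(1)-\varphi(h(1))\one$, $f(1)-x\one$ and the modes of degree at least $2$. All of these except $f(1)-x\one$ kill $v$, and $\C[f(1)]v$ is free. The proof of Lemma \ref{refine}(c) gives $H^1(\kk_\tau,\C(x)\ot\widehat M(\varphi))\ne0$. So this irreducible module has a type which is not defined over $\C$.
\end{exa}

\begin{exa}\label{ex3}
Let $\kappa=-2$, let $x$ be transcendental, and let $\tau$ be the type of $\kappa\td+\frac x2ht^{-1}$. The Sugawara operator $S_2=\frac14h(1)^2+\cdots$ of degree $2$ is central. It acts by $x^2/4$ on $\kk_\tau$-invariant vectors, so $S_2-x^2/4$ is locally nilpotent on every $\M\in\CC_\tau$. Hence $S_2-\mu$ is bijective on $I(\M)$ for all $\mu\in\C$. By Schur's lemma, $I(\M)$ has no irreducible submodule.
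\end{exa}

\subsection{Smooth $\tg$-modules}
Let $\g$ be arbitrary again, and let $\tg=\hg\oplus\C d$, where $d$ is the degree derivation.

\begin{cor}
Let $\kappa\ne-h^\vee$. An irreducible smooth $\tg$-module of level $\kappa$ remains irreducible over $\hg$. It is determined up to isomorphism by the pair $(\tau,V)$ of Theorem \ref{B} and the eigenvalue of the Casimir operator. For every pair which occurs, this eigenvalue can be any complex number.
\end{cor}

\begin{proof}
Let $L(0)$ be the Sugawara energy operator of $\hg$. The Casimir operator is $2(\kappa+h^\vee)(d+L(0))$. It commutes with $\tg$, so it acts by a scalar on an irreducible module. Hence $d$ preserves all $\hg$-submodules. Conversely, for every $\mu\in\C$ the formula $d=\mu-L(0)$ extends a smooth $\hg$-module to $\tg$. Now apply Theorem \ref{B}.
\end{proof}

\end{document}
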